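\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\CS}{\mathcal S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fN}{\mathfrak N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bp}{\mathbf p}
\newcommand{\bP}{\mathbf P}
\newcommand{\bw}{\mathbf w}
\newcommand{\bW}{\mathbf W}
\newcommand{\bz}{\mathbf z}
\newcommand{\bM}{\mathbf M}
\newcommand{\brho}{\boldsymbol\rho}
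\newcommand{\eps}{\epsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the prime factors of $ab+1$ for thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ and $\B$ be arbitrary subsets of $[1,N]$ of density at least $\exp(-(\log N)^{1/2-\eps})$. We prove that almost every prime up to $N^{2-o(1)}$ divides some $ab+1$ with $a\in\A$, $b\in\B$, and that some $ab+1$ has no prime factor above $N^{o(1)}$. For density $\delta\ge\exp(-(\log N)^{1/3-\eps})$ we find a prime factor larger than $(\delta/\log N)^CN^2$.
\end{abstract}
\maketitle

\section{Introduction}

Consider a large integer $N$ and two sets of integers $\A,\B\subset[1,N]$. Writing $P^+(n)$ for the greatest prime factor of $n$, put
$$
\varGamma^+(\A,\B)=\max_{a\in\A,\,b\in\B}P^+(ab+1),\qquad
\varGamma^-(\A,\B)=\min_{a\in\A,\,b\in\B}P^+(ab+1).
$$
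S\'ark\"ozy and Stewart \cite{SS} asked how large $\varGamma^+$ must be when only the cardinalities of the two sets are known. Their estimate was improved by Stewart \cite{St}, by Matom\"aki \cite{Ma}, and then by Fouvry, who proved

\begin{theorema}[{\cite[Theorem 3]{Fo}}]\label{thA}
Fix $0<\kappa<1$. If $|\A|\ge|\B|\ge N/(\log N)^\kappa$, then
$$\varGamma^+(\A,\B)\ge N^{1+(1-o(1))|\A|/N}.$$
\end{theorema}

This exponent is close to $2$ only when $\A$ fills nearly all of $[1,N]$. As soon as the density of $\A$ tends to zero, Theorem \ref{thA} and its predecessors give no more than $N^{1+o(1)}$. The expected truth is quite different.

\begin{conjecture}[{\cite[Conjecture 1]{SS}}]\label{conj}
For every $\delta>0$ there is $C(\delta)>0$ such that $\varGamma^+(\A,\B)\ge C(\delta)N^2$ whenever $N$ is large and $|\A|,|\B|>\delta N$.
\end{conjecture}

We obtain the exponent $2$ for sets which may be much thinner than any negative power of $\log N$.

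\subsection{The divisors of $ab+1$}
By the large sieve, most primes up to $N^{1-o(1)}$ divide some $ab+1$. Our main result doubles this exponent, and it is not confined to primes.

\begin{theorem}\label{th1}
Let $0<\eps\le1/5$, $N\ge N_0(\eps)$ and $\delta=\exp(-(\log N)^{1/2-\eps})$. Let $\A,\B\subset[1,N]$ satisfy $|\A|,|\B|\ge\delta N$. Denote by $\CS$ the set of positive integers
$$\ell\le N^2\exp\bigl(-(\log N)^{5/6}\bigr)$$
which have no prime factor $\le\exp(\sqrt{\log N})$ and which divide none of the numbers $ab+1$ with $a\in\A$, $b\in\B$. Then
$$\sum_{\ell\in\CS}\frac1\ell<\delta.$$
\end{theorem}

Some condition on the small prime factors of $\ell$ is necessary, since $\A$ may consist of even numbers. Choosing $\ell$ to be a prime, or a product of many primes, we get

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{th1},
$$
\varGamma^+(\A,\B)\ge\tfrac12N^2\exp\bigl(-(\log N)^{5/6}\bigr),\qquad
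\varGamma^-(\A,\B)\le3\exp\bigl((\log N)^{5/6}\bigr).
$$
\end{corollary}

\subsection{A bound polynomial in the density}
If one large prime factor is all that is wanted, the loss can be made polynomial.

\begin{theorem}\label{th2}
There is an absolute constant $C$ with the following property. Let $0<\eps\le 1/10$, $N\ge N_0(\eps)$ and $\delta\ge\exp(-(\log N)^{1/3-\eps})$. If $\A,\B\subset[1,N]$ satisfy $|\A|,|\B|\ge\delta N$, then
$$\varGamma^+(\A,\B)\ge\Bigl(\frac{\delta}{\log N}\Bigr)^CN^2.$$
\end{theorem}

For $\delta\le1/\log N$ the bound is at least $\delta^{2C}N^2$. This is optimal apart from the value of $C$, as the example $\A=\B=[1,\lceil\delta N\rceil]$ shows. The theorem applies, for instance, to any two sets of primes of positive relative density. For fixed $\delta$ it falls short of Conjecture \ref{conj} by a power of $\log N$, and none of our results reaches sets of size $N^{1-c}$.

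\section{Tools from analytic number theory}

We write $\LL=\log x$, with $x$ large, and $\ee(\xi)=\exp(2\pi i\xi)$. The notation $n\sim M$ means $M<n\le2M$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm of a sequence or the operator norm of a matrix. For a finitely supported sequence $G$ we put
$$\widehat G(\theta,t)=\sum_{n\ge1}G(n)\,\ee(\theta n)\,n^{-1/2-it}.$$

\subsection{Convolutions in progressions to very large moduli}
Theorem \ref{th1} concerns the convolution of two arbitrary sequences of length about $x^{1/2}$, to moduli as large as $x^{1-o(1)}$. Methods based on Kloosterman sums stay close to the level $x^{1/2}$; see \cite{FR} and \cite{Pa}. We shall count only those $uv+1$ which are divisible by a number $dq$ of a special shape.

Fix $0<\gamma\le1/10$, and let $y$ satisfy
\begin{equation}\label{ycond}
y\le\LL/\log\LL,\qquad y^K\ge\LL^{100/\gamma},\qquad\text{where }K=\lfloor y^{1/2-2\gamma}\rfloor.
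\end{equation}
Let $J$ be the number of primes $p\sim y$, and let $\Pi$ be their product. There are $\fD=\binom JK$ divisors of $\Pi$ with exactly $K$ prime factors. Let $y^K\le D\le(2y)^K$, and let $\DD$ be any set of such divisors with $d\sim D$. With an absolute constant $C_1$, put
$$B=D^4,\qquad Q=D^{C_1},\qquad H=\frac{x}{DQ},\qquad\HH=(H/4,5H].$$
Finally, $\QQ$ is the set of primes $q\sim Q$, and $\Theta$ is the set of rationals modulo $1$ with denominator at most $B$. For large $x$ we have
\begin{equation}\label{sizes}
8^K,\ \LL\le D^{\gamma/100},\quad\Pi Q=x^{o(1)},\quad J/K\ge(2y)^{1/2+\gamma},\quad\fD\ge D^{1/2+\gamma}.
\end{equation}

\begin{theorem}\label{th3}
There are absolute constants $C_1,C_2$ such that the following holds for $x\ge x_0(\gamma)$. Let $UV=x$ and $V\le U\le DV$. Let $(\alpha_u)_{u\sim U}$ and $(\beta_v)_{v\sim V}$ be bounded by $1$ in modulus, and put
$$R(h)=\sum_{d\in\DD}\ \sum_{q\in\QQ}\ \sum_{uv+1=dqh}\alpha_u\beta_v.$$
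Let $F$ be a sequence supported in $\HH$ such that
\begin{equation}\label{unif}
|\widehat F(\theta,t)|\le\eta\sqrt H\qquad(\theta\in\Theta,\ |t|\le x^2).
\end{equation}
Then
$$\sum_h\overline{F(h)}R(h)\ll_\gamma\fD Q\sqrt H\,\bigl(D^{-\gamma/6}\|F\|+D^{C_2}\eta\sqrt H\bigr).$$
\end{theorem}

The sequence $R$ is supported in $\HH$, and its natural size is $\fD Q$ up to logarithms. The saving can thus be as large as $\exp(\LL^{1/2-2\gamma})$, with no assumption on $\alpha$ and $\beta$.

\subsection{Origin of the method}
The proof continues a line of work begun by Tao \cite{Ta}, Helfgott and Radziwi\l\l\ \cite{HR}, and Pilatte \cite{Pi}. Its immediate source is the determinant graph of OpenAI \cite{O2} (see also \cite{O1}), which was developed further in \cite{LWW}, \cite{Li} and \cite{Hu}. From these papers we take the following ideas:
\begin{itemize}
\item squaring out the cofactor $h$, which produces a graph on plane lattice vectors with small mutual determinant;
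\item inserting a common auxiliary factor, and subtracting a major arc kernel;
\item imposing a Diophantine condition which separates the neighbours of a vertex;
\item modelling divisibility by random lines, and returning to the integers through high moments.
\end{itemize}
We use none of their results. Their estimates save fixed powers of $\LL$, which is not enough for sets of density below $(\log N)^{-A}$. The statement nearest to Theorem \ref{th3} is \cite[Theorem 12]{Hu}, which treats the primes and the M\"obius function with a saving $\LL^{-A}$.

Our argument differs in two respects. The number $K$ of small primes is almost $\LL^{1/2}$, and these primes are never treated as random: they serve only to give the graph a large degree. The single prime $q$ carries all the randomness. The graph then becomes a random submatrix of a fixed matrix, in the spirit of \cite{RV}, and the matrix Chernoff inequality replaces the combinatorial study of long closed walks. The major arcs are handled with ideas of Matom\"aki and Radziwi\l\l\ \cite{MR}.

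\section{Analytic preparation}

\subsection{Lemmas on exponential sums}

\begin{lemma}\label{lexp}
Let $M\ge2$, let $I\subset[M,100M]$ be an interval, and let $\theta$ be a rational with denominator $b$. Write
$$\sum_{m\in I}\ee(\theta m)m^{-it}=\one_{\theta\in\Z}\int_I\xi^{-it}\,d\xi+\Delta.$$
Then $\Delta\ll b(1+|t|)$. If $b^4\le M\le x$ and $|t|\le2x^2$, then also
$$\Delta\ll M\exp\bigl(-c(\log M)^3/\LL^2\bigr)$$
for an absolute $c>0$.
\end{lemma}

\begin{proof}
The first bound is partial summation, and it implies the second when $|t|\le M^{1/2}$. Otherwise the integral is $O(M^{1/2})$. Splitting $m$ into classes modulo $b$ and into dyadic ranges, we meet sums $\sum_{N_1<n\le N_2}(n+\xi)^{-it}$ with $N_2\le2N_1$, $N_1\asymp M/b$ and $0<\xi\le1$. If $|t|<N_1$, such a sum is $O(N_1/|t|)$ by the Kusmin--Landau inequality. If $|t|\ge N_1$, its modulus is at most $10N_1\exp(-(\log N_1)^3/(134\log^2|t|))$ by Vinogradov's bound in the form of \cite[Theorem 2]{Ford}.
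\end{proof}

\begin{lemma}\label{lprime}
Let $0<\eps<1/3$, and let $\chi$ be a character modulo $b\le\exp(\LL^{1/3})$. For $30\le|t|\le x^2$ and $x^{1/2}\le M\le x$, we have
$$\sum_{p\le M}\chi(p)p^{-it}\log p\ll_\eps M\LL^2\bigl(|t|^{-1}+\exp(-\LL^{1/3-\eps})\bigr).$$
\end{lemma}

\begin{proof}
The Vinogradov--Korobov theorem (see \cite[Theorem 1.1]{Kh}) states that $L(\sigma+i\tau,\chi)\ne0$ for $|\tau|\ge10$ and
$$\sigma\ge1-c\big/\bigl(\log 3b+(\log|\tau|)^{2/3}(\log\log|\tau|)^{1/3}\bigr).$$
Apply Perron's formula to $-(L'/L)(s+it,\chi)$, truncated at the height $\min(|t|/2,\exp(\LL^{1/3}))$, and move the contour to $\Re s=1-\LL^{-2/3-\eps/2}$. No pole is crossed, and $L'/L\ll\LL^2$ on the new contour.
\end{proof}

\subsection{Two mean square inequalities}
The first is of Hal\'asz--Montgomery type. It will matter that its constant is asymptotically $1$.

\begin{lemma}\label{lbessel}
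There is an absolute $\sigma\in(0,1/30]$ with the following property. Let $G$ be supported in $(M,20M]$, where $x^{1/3}\le M\le x$. Let $\Theta'$ be a set of rationals modulo $1$ with denominators at most $x^\sigma$, and let $\TT\subset[-x^2,x^2]$ have measure at most $x^{7\sigma}$. Then
$$\frac1{2\pi}\sum_{\theta\in\Theta'}\int_\TT|\widehat G(\theta,t)|^2\,dt\le\bigl(1+O(x^{-\sigma})\bigr)\|G\|^2.$$
\end{lemma}

\begin{proof}
Fix a smooth $W$ with $\one_{[1,20]}\le W\le\one_{[1/2,21]}$. By duality it suffices to show, for $g\in L^2(\Theta'\times\TT)$, that
$$\sum_nW(n/M)\Bigl|\sum_\theta\int_\TT g(\theta,t)\,\ee(\theta n)\,n^{-1/2-it}\,dt\Bigr|^2\le\bigl(2\pi+O(x^{-\sigma})\bigr)\|g\|_2^2.$$
Expand the square and sum over $n$ by Lemma \ref{lexp} and partial summation. For an absolute $c'>0$, the error is $\ll x^{-c'}\|g\|_1^2\le x^{9\sigma-c'}\|g\|_2^2$. The main term is
$$\sum_\theta\int_0^\infty W(\xi/M)\Bigl|\int_\TT g(\theta,t)\xi^{-it}\,dt\Bigr|^2\frac{d\xi}\xi\le2\pi\|g\|_2^2,$$
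by Plancherel's formula. Take $\sigma\le c'/10$.
\end{proof}

\begin{lemma}\label{ltypeI}
Let $\Theta_\QQ$ consist of $0$ and the fractions $a/q$ with $q\in\QQ$, $0<a<q$. For finitely supported sequences $\alpha,\beta$, put $\tilde\alpha(\theta)=\sum\alpha_u\ee(\theta u)$, and define $\tilde\beta$ likewise. Then
$$\sum_{q\in\QQ}\Bigl|\sum_{u,v}\alpha_u\beta_v\Bigl(\one_{q\mid uv+1}-\frac1q\Bigr)\Bigr|\ll\frac1Q\Bigl(\sum_{\theta\in\Theta_\QQ}|\tilde\alpha(\theta)|^2\Bigr)^{1/2}\Bigl(\sum_{\theta\in\Theta_\QQ}|\tilde\beta(\theta)|^2\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
The sums of $\alpha$ over the classes modulo $q$ form a vector $\tilde\alpha(0)q^{-1}\one+\alpha^0$, where $\|\alpha^0\|^2=q^{-1}\sum_{0<a<q}|\tilde\alpha(a/q)|^2$. The same holds for $\beta$. The symmetric matrix $(\one_{q\mid uv+1}-1/q)_{u,v\bmod q}$ has norm at most $2$, and it sends $\one$ to a vector of norm $1$. The term of index $q$ is therefore at most
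$$2\bigl(\|\alpha^0\|+|\tilde\alpha(0)|/q\bigr)\bigl(\|\beta^0\|+|\tilde\beta(0)|/q\bigr).$$
Sum over $q$ by Cauchy's inequality.
\end{proof}

\subsection{Random submatrices}
Let $\mathbf X_i$ be independent positive semidefinite matrices of order at most $n$, with $\|\mathbf X_i\|\le\lambda$ and $\|\sum\mathbb E\mathbf X_i\|\le\mu$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} bounds the probability that $\|\sum\mathbf X_i\|\ge t$ by $n(\exp(1)\mu/t)^{t/\lambda}$, for $t\ge6\mu$. Hence, for $z\ge1$,
\begin{equation}\label{chern}
\mathbb P\Bigl(\Bigl\|\sum\mathbf X_i\Bigr\|>6\mu+z\lambda\Bigr)\le n2^{-z}.
\end{equation}

\begin{lemma}\label{lsample}
Let $\bM$ have at most $n$ rows and at most $n$ columns. Partition the rows into classes and group these classes into families; do the same for the columns. Suppose that
\begin{itemize}
\item[(i)] $\|\bM\|\le Q\nu$;
\item[(ii)] the submatrix formed by one class of rows, or by one class of columns, has norm at most $Q^{1/2}\nu$;
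\item[(iii)] the intersection of a class of rows with a class of columns has norm at most $\nu$.
\end{itemize}
Independently in each family keep at most one class, each class being kept with probability at most $1/Q$. Then, for $z\ge1$, the resulting submatrix has norm at most $(6+z)\nu$ with probability at least $1-3n^22^{-z}$.
\end{lemma}

\begin{proof}
Select the columns first, and call the result $\bM'$. Then $\bM'\bM'^*$ is a sum of independent positive semidefinite matrices, one for each family. Each has norm at most $Q\nu^2$, and the expectation of the sum is dominated by $\bM\bM^*/Q$. By \eqref{chern}, $\|\bM'\|^2\le(6+z)Q\nu^2$ outside an event of probability $n2^{-z}$. In the same way, each class of rows of $\bM'$ has squared norm at most $(6+z)\nu^2$, outside an event of probability $n2^{-z}$. If none of these events occurs, select the rows and apply \eqref{chern} once more, with $\mu=\lambda=(6+z)\nu^2$.
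\end{proof}

\section{Proof of Theorem \ref{th3}}

\subsection{Notations and first reductions}
Implied constants may depend on $\gamma$. The exponents in the factors $D^{O(1)}$ below are absolute and independent of $C_1$. We take $C_1$ so large that all these factors, and all the fixed powers of $B$ and $D$ that occur, are at most $Q^\sigma$. Put
$$X=x/D,\qquad\fN=\fD^2QX=\fD^2Q^2H,$$
and note that $\fN\ge Qx$. Define
$$f_d(j)=\sum_{uv+1=dj}\alpha_u\beta_v,\qquad f=\sum_{d\in\DD}f_d.$$
These sequences are supported in $(X/2,5X]$, and $R(h)=\sum_{q\in\QQ}f(qh)$. Shiu's bound \cite{Sh} for $\tau^2$ in the class $-1\bmod d$ gives
\begin{equation}\label{fnorm}
\|f_d\|^2\ll X\LL^3,\qquad\|f\|^2\ll\fD^2X\LL^3.
\end{equation}
An integer up to $x^2$ has $O(\LL)$ prime factors. So, for $G=f$ or $G=f_d$, the Dirichlet convolution with $\one_\QQ$ satisfies
\begin{equation}\label{conv}
\|\one_\QQ*G\|^2\ll Q\LL\|G\|^2.
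\end{equation}

Let $Z=\lfloor Q/B^3\rfloor$. Define even functions on $\Z$ by
$$\phi_0(z)=\one_{z=0},\qquad\phi_1(z)=\frac1Z\max\Bigl(0,1-\frac{|z|}Z\Bigr)\sum_{\theta\in\Theta}\ee(\theta z),\qquad\phi=\phi_0-\phi_1,$$
and extend them by $0$ to nonintegral arguments. We have $\phi_1\ll B^5/Q$ and $|\phi|\le2$. The Fourier transform of $\phi$ is
$$\tilde\phi(\vartheta)=\sum_z\phi(z)\ee(-\vartheta z)=1-\sum_{\theta\in\Theta}\Bigl(\frac{\sin\pi Z(\vartheta-\theta)}{Z\sin\pi(\vartheta-\theta)}\Bigr)^2.$$
The points of $\Theta$ are $B^{-2}$ apart. Therefore
\begin{equation}\label{phihat}
\tilde\phi(\vartheta)\ll1,\qquad\tilde\phi(\vartheta)\ll Z^2|\vartheta-\theta|^2+B^4Z^{-2}
\end{equation}
for every rational $\theta$ with denominator at most $B$. Consider the form
$$\mathfrak B(G,G')=\sum_{\substack{q,q'\in\QQ\\q\ne q'}}\ \sum_{j,j'}G(j)\overline{G'(j')}\,\phi(qj-q'j').$$
The central step of the paper is

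\begin{proposition}\label{pminor}
We have $\mathfrak B(f,f)\ll D^{-\gamma/3}\fN$.
\end{proposition}

We deduce it from an estimate for a determinant sum. Let $g\le D^\gamma$ divide $\Pi$, and put
$$E=D/g,\qquad Y=EQ,\qquad\EE=\EE_g=\{e:ge\in\DD\},\qquad\nu=1+|\EE|/\sqrt E.$$
Let $\QQ_1,\QQ_2$ be disjoint subsets of $\QQ$, and let $\Phi,\Phi'$ be functions bounded by $1$. Define
\begin{equation}\label{Sigma}
\Sigma=\sum_{\substack{e,e'\in\EE\\(e,e')=1}}\ \sum_{\substack{q\in\QQ_1\\q'\in\QQ_2}}\ \sum_{\substack{u,u'\sim U\\v,v'\sim V}}\Phi(u,v)\Phi'(u',v')\,\phi\Bigl(\frac{\det(\bp,\bp')+eq-e'q'}{gee'}\Bigr),
\end{equation}
where $\bp=(equ,v)$ and $\bp'=(e'q'u',v')$.

\begin{proposition}\label{pdet}
We have $\Sigma\ll4^K\LL^2D^{\gamma/10}\nu\,Qx$.
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{pminor}]
We first note that $\mathfrak B(f_{d'},f_d)\ll QX\LL^4$. Indeed, with the terms $q=q'$ restored this follows from Parseval's formula and \eqref{fnorm}--\eqref{phihat}. Those terms force $j=j'$, so they contribute $O(QX\LL^3)$.

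If $(d,d')>D^\gamma$, then $d$ and $d'$ share at least $k=\lceil\gamma\log D/\log2y\rceil$ primes. By \eqref{sizes}, the number of such pairs is at most $\fD^22^K(K/J)^k\le2^K\fD^2D^{-\gamma/2}$. Their contribution is acceptable.

Now fix $(d,d')=g\le D^\gamma$, and write $d=ge$, $d'=ge'$. In $\mathfrak B(f_{d'},f_d)$ put $j=(uv'+1)/d'$ and $j'=(u'v+1)/d$. Then
$$qj-q'j'=\frac{eq(uv'+1)-e'q'(u'v+1)}{gee'},$$
which is the argument of $\phi$ in \eqref{Sigma}. When this is an integer, $e'\mid uv'+1$ and $e\mid u'v+1$ automatically. The remaining conditions $g\mid uv'+1$ and $g\mid u'v+1$ are averages of products of characters modulo $g$, which we absorb into $\Phi$ and $\Phi'$. Finally, $\one_{q\ne q'}$ is four times the probability that $q\in\QQ_1$ and $q'\in\QQ_2$, for a random partition of $\QQ$. So the pairs with $(d,d')=g$ contribute four times an average of sums $\Sigma$.

Since $\sum_g|\EE_g|\le2^K\fD$, Proposition \ref{pdet} and \eqref{sizes} bound the total by
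$$\ll4^K\LL^2D^{\gamma/10}Qx\bigl(D^\gamma+2^K\fD D^{(\gamma-1)/2}\bigr)\ll8^K\LL^2D^{-2\gamma/5}\fN\ll D^{-\gamma/3}\fN.\qedhere$$
\end{proof}

Proposition \ref{pdet} is proved in \S\S\ref{sreg}--\ref{ssample}. Since $|eq-e'q'|\le3Y$ and $gee'Z\le Y$, a term of \eqref{Sigma} can be nonzero only if
\begin{equation}\label{support}
|\det(\bp,\bp')|\le4Y.
\end{equation}
We shall use twice the identity
\begin{equation}\label{cramer}
\det(\mathbf a,\mathbf c)\,\mathbf b=\det(\mathbf a,\mathbf b)\,\mathbf c+\det(\mathbf b,\mathbf c)\,\mathbf a.
\end{equation}

\subsection{Regular vectors}\label{sreg}
Call $\bp=(p_1,p_2)\in\Z^2$, with $p_2\sim V$, \emph{regular} if no nonzero $\bw\in\Z^2$ satisfies
\begin{equation}\label{irreg}
|w_2|\le VQ^{-3/4},\qquad|\det(\bp,\bw)|\le Q^{1/4}.
\end{equation}
Taking $\bw$ proportional to $\bp$ shows that a regular vector has $\gcd(p_1,p_2)<2Q^{3/4}$.

\begin{lemma}\label{lgeom}
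Let $\bp$ be regular, and let
$$\Omega_\bp=\{\bw\in\Z^2:|w_2|\le2V,\ |\det(\bp,\bw)|\le200Y\}.$$
In a suitable basis of $\Z^2$, this set lies in a box $|z_1|\le L_1$, $|z_2|\le L_2$ with
$$Q^{1/4}\ll L_2\le L_1\ll DQ^{3/4},\qquad L_1L_2\ll Y.$$
Consequently $|\Omega_\bp|\ll Y$. Moreover $\Omega_\bp$ contains $O(Q/E)$ points of any coset of $e'\Z^2$ with $e'\sim E$, and $O(DQ^{3/4})$ points of any subgroup of index $q\in\QQ$.
\end{lemma}

\begin{proof}
The unit ball of the norm $\max(|w_2|/V,|\det(\bp,\bw)|/Y)$ has area $\asymp Y$. Its successive minima satisfy $\lambda_1\lambda_2\asymp1/Y$ by Minkowski's theorem, and $\lambda_1\ge Q^{-3/4}/E$ by regularity. In a reduced basis we may take $L_i\asymp1/\lambda_i$. The coset contains $O(L_1L_2/E^2)$ points of the box, because $L_2\gg E$. Since $2L_1<q$, a point of the subgroup in the box is determined by a suitable one of its two coordinates.
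\end{proof}

We now show that the terms of $\Sigma$ with $\bp$ or $\bp'$ irregular contribute $O(Qx)$. By symmetry it is enough to consider $\bp$. Write $n=eq$ and $n'=e'q'$; these are distinct, and $q'\nmid n$.

Fix $n$. If $(nu,v)$ is irregular, then for some $1\le w_2\le VQ^{-3/4}$ the number $nuw_2$ is within $Q^{1/4}$ of a multiple of $v$. Given $v$ and $w_2$, this allows
$$\ll(U/V)\bigl(Q^{1/4}+(nw_2,v)\bigr)$$
values of $u$. We have $\sum_{v\le2V}(m,v)\le2V\tau(m)$ and $\tau(n)\le2^{K+1}$. Hence there are $O(xQ^{-1/2})$ irregular pairs $(u,v)$ for each of the at most $DQ$ values of $n$.

\emph{The part $\phi_0$.} Fix an irregular $\bp$ and a vector $\bw$ as in \eqref{irreg}. We count the solutions of $\det(\bp,\bp')=n'-n$. Put $m=\det(\bp,\bw)$ and $m'=\det(\bp',\bw)$. By \eqref{cramer},
$$m\bp'=(n'-n)\bw+m'\bp.$$
The second coordinate gives $m'\ll DQ^{1/4}$, and the first gives $n'(mu'-w_1)=n(m'u-w_1)$. Hence $q'\mid m'u-w_1$.

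This integer is not zero. Otherwise $u$ would divide $m=nuw_2-vw_1$, so $m=0$; then $w_1=mu'=0$, and then $w_2=0$. So there are $O(D^2Q^{1/4}\LL)$ choices of $n'$. For each of them $v'$ is determined modulo $n'v/(nu,n'v)$. This modulus is at least $V/3$, because $(nu,n'v)$ divides $n'-n$. So there are $O(1)$ pairs $(u',v')$, and the total contribution is $\ll Qx\,D^{O(1)}Q^{-1/4}$.

\emph{The part $\phi_1$.} Given $\bp$, there are $O(Y+(nu,v))$ vectors $\bp'$ with $p_2'\sim V$ which satisfy \eqref{support}. Each has $O(D\LL)$ possible divisors $n'$ of its first coordinate. Now $\phi_1\ll B^5/Q$ and $\sum_{u,v}(nu,v)\ll x\tau(n)\LL$. The contribution is thus $\ll Qx\,D^{O(1)}Q^{-1/2}$.

It remains to bound $\Sigma^{\rm reg}$, the part of $\Sigma$ in which both vectors are regular.

\subsection{Dissection into blocks}
A \emph{left vertex} is a triple $(s,q,\bP)$ with
$$s\mid\Pi,\quad q\in\QQ_1,\quad\bP\in\Z^2,\quad s\mid P_1,\quad P_2\sim V,\quad\bP\not\equiv\mathbf 0\pmod q.$$
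Its \emph{slope} is $P_1/P_2$. It is \emph{arithmetic} if $\bP=(squ,v)$ with $u\sim U$. \emph{Right vertices} $(s',q',\bP')$ are defined in the same way, with $q'\in\QQ_2$. Given one vertex of each kind, put
$$r=(s,s'),\quad e=s/r,\quad e'=s'/r,\quad\bp=(P_1/r,P_2),\quad\bp'=(P_1'/r,P_2').$$
The \emph{entry} attached to this pair is
$$\phi\Bigl(\frac{\det(\bp,\bp')+eq-e'q'}{gee'}\Bigr)$$
if $e,e'\in\EE$ and $\bp,\bp'$ are regular, and it is $0$ otherwise.

All elements of $\EE$ have the same number $K'\le K$ of prime factors. For coprime $e,e'\in\EE$ there are $2^{J-2K'}$ divisors $r$ of $\Pi/(ee')$. Also, a regular vector is nonzero modulo every prime of $\QQ$. Therefore $\Sigma^{\rm reg}$ equals $2^{2K'-J}$ times the sum, over all pairs of arithmetic vertices, of the entry multiplied by $\Phi(u,v)\Phi'(u',v')$. The number of arithmetic vertices is $O(2^JQx)$.

Let $S\le\Pi$ be a power of $2$. If an entry is nonzero and $s\sim S$, then $S/2<s'\le4S$. By \eqref{support} we also have $|\det(\bP,\bP')|\le4rY\le8SQ$. Cut the real line into intervals $I$ of length $8SQ/V^2$, and let $3I$ be the union of $I$ and its two neighbours. The \emph{block} $(S,I)$ consists of
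\begin{itemize}
\item the left vertices with $s\sim S$ and slope in $I$;
\item the right vertices with $S/2<s'\le4S$ and slope in $3I$.
\end{itemize}
Each nonzero entry belongs to exactly one block, and each vertex belongs to $O(1)$ blocks.

\subsection{The matrix of a block}
Let $\bM$ be the matrix of entries of a block, on all its vertices, whether arithmetic or not. Two vertices on the same side are in the same \emph{family} if they have the same prime $q$. They are in the same \emph{class} if, in addition, their vectors span the same line modulo $q$.

\begin{lemma}\label{lblock}
The matrix $\bM$ satisfies (i), (ii) and (iii) of Lemma \ref{lsample}, with $\nu$ replaced by $O(\nu)$.
\end{lemma}

\begin{proof}
(i) Decompose $\bM$ according to $(e,e')$, into at most $D^2$ pieces. Each piece is a direct sum over $r$. Fix $e,e',r$, so that the rows are indexed by $(q,\bp)$ and the columns by $(q',\bp')$. We may assume that some entry is nonzero; let $\bp_0$ be the regular vector of its row. Since $r>S/(2E)$, all the vectors $\bp,\bp'$ lie in $\Omega_{\bp_0}$. Put $m=gee'\le4D^2$. Then
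$$\phi(z/m)=\int_0^1\tilde\phi(m\vartheta)\,\ee(\vartheta z)\,d\vartheta\qquad(z\in\Z).$$
For a vector $\psi$ indexed by the rows, let $\Psi_\bp(\vartheta)=\sum_q\psi(q,\bp)\ee(\vartheta eq)$. Then $\sum_\bp\int_0^1|\Psi_\bp|^2=\|\psi\|^2$, and similarly for the columns. By Cauchy's inequality, the norm we seek is at most
$$\sup_\vartheta|\tilde\phi(m\vartheta)|\cdot\|\mathbf E_\vartheta\|,\qquad\text{where }\mathbf E_\vartheta=\bigl(\ee(\vartheta\det(\bp,\bp'))\bigr)_{\bp,\bp'}.$$
Enlarge the index set to the box of Lemma \ref{lgeom}. There $\det(\bp,\bp')=\pm(z_1z_2'-z_2z_1')$. So $\mathbf E_\vartheta$ is a tensor product of two matrices, each with the same norm as $(\ee(\vartheta z_1z_2))_{|z_1|\le L_1,|z_2|\le L_2}$. Choose a reduced fraction $a/b$ with $b\le Q/B$ and $|\vartheta-a/b|\le B/(bQ)$. The usual estimate for bilinear exponential sums gives
$$\|\mathbf E_\vartheta\|\ll\sum_{|z|\le2L_2}\min\Bigl(L_1,\frac1{\operatorname{dist}(\vartheta z,\Z)}\Bigr)\ll\Bigl(\frac{L_2}b+1\Bigr)(L_1+b\log 2b).$$
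If $b>B$, this is $O(Y\LL/B)$. If $b\le B$, we use $\|\mathbf E_\vartheta\|\ll Y$ together with \eqref{phihat}, which gives
$$\tilde\phi(m\vartheta)\ll(ZmB/Q)^2+B^4Z^{-2}\ll1/B.$$
Altogether $\|\bM\|\ll D^2Y\LL/B\ll Q$.

(ii) and (iii). Write $\bM=\bM_0-\bM_1$, according to $\phi=\phi_0-\phi_1$. We bound the sums of the moduli of the entries along a row; the columns are symmetric. Fix the left vertex $(s,q,\bP)$.

\emph{A full row of $\bM_0$ has sum $O(Q\nu^2)$.} Choose $e$ and $e'$, which determine $r$, $s'$ and $\bp$. We need $\det(\bp,\bp')=e'q'-eq$, so $\bp'\in\Omega_\bp$ determines $q'$. Modulo $e'$ we have $p_1'\equiv0$ and $p_1p_2'\equiv-eq$, where $eq$ is invertible. Thus $\bp'$ lies in one coset of $e'\Z^2$. By Lemma \ref{lgeom}, the row sum is $O(|\EE|^2Q/E)$.

\emph{A row of $\bM_0$ has at most one nonzero entry in each class.} Suppose that $(s',q',\bP')$ and $(s'',q',\bP'')$ lie in one class and give nonzero entries. Let $(r_1,e_1)$ and $(r_2,e_2)$ be the corresponding values of $(r,e)$. Then
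$$\det(\bP,\bP')=s'q'-sq,\qquad\det(\bP,\bP'')=s''q'-sq.$$
These two numbers are congruent and nonzero modulo $q'$. As $\bP'$ and $\bP''$ are proportional modulo $q'$, it follows that $\bP'-\bP''=q'\bW$ with $\bW\in\Z^2$. Moreover $\det(\bP,\bW)=s'-s''$ and $|W_2|\le V/Q$.

Now $r_1\mid P_1'$, and $r_1\mid s=e_2r_2\mid e_2P_1''$. Hence $\bw=(e_2W_1/r_1,\,e_2W_2)$ has integer coordinates. For the regular vector $\bp=(P_1/r_1,P_2)$ we get
$$|w_2|\le2DV/Q,\qquad|\det(\bp,\bw)|=e_2|s'-s''|/r_1\le2e_1e_2\le8D^2.$$
By \eqref{irreg}, $\bw=\mathbf 0$. Thus $\bP'=\bP''$ and $s'=s''$.

\emph{The rows of $\bM_1$.} Choose $e,e',q'$, and then $\bp'\in\Omega_\bp$. By Lemma \ref{lgeom} and the bound $\phi_1\ll B^5/Q$, a full row has sum $\ll D^{O(1)}Q$. Within one class, $q'$ is fixed and $\bp'$ lies in a subgroup of index $q'$, so the sum is $\ll D^{O(1)}Q^{-1/4}$.

By Schur's test, the squared norm of a matrix is at most its largest row sum times its largest column sum. Applied to $\bM_0$ and to $\bM_1$, this gives $O(Q\nu^2)$ for the submatrices in (ii), and $O(1)$ for those in (iii).
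\end{proof}

\subsection{Selection of the arithmetic vertices}\label{ssample}
Put $\Lambda=\Pi Q=x^{o(1)}$. Only the blocks containing an arithmetic left vertex $(s,q,\bP)$ with a nonzero row need be considered. Fix such a vertex in each of them. By regularity, $\gcd(P_1,P_2)\le\Lambda$. Divide $\bP$ by this gcd to get a primitive vector $\bP^*=(\rho_1,\rho_1')$, and complete it to a matrix
$$\mathbf G=\begin{pmatrix}\rho_1&\rho_2\\\rho_1'&\rho_2'\end{pmatrix}\in{\rm SL}_2(\Z),\qquad0\le\rho_2<\rho_1.$$
We have $U/\Lambda\le\rho_1\le4\Lambda U$, $V/\Lambda\le\rho_1'\le2V$ and $0<\rho_2'\le2\rho_1'$.

Let $\brho=(\rho_1,\rho_2)$. This vector determines $\rho_1'$ modulo $\rho_1$, and $U\ge V$, so it leaves $O(\Lambda)$ choices for $\bP^*$. The block is determined by $\bP^*$ and $S$. Hence
\begin{equation}\label{mult}
\text{each }\brho\in[0,4\Lambda U]^2\text{ comes from }O(\Lambda^2)\text{ blocks.}
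\end{equation}

\emph{The matrices of the blocks are few in number.} Use the coordinates $\bz=\mathbf G^{-1}\bW$. If $|W_2|\le2V$ and $\det(\bP^*,\bW)\ll\Lambda$, then $z_2=\det(\bP^*,\bW)$ and $z_1=(W_2-z_2\rho_2')/\rho_1'$ are both $O(\Lambda)$. This applies to the vector $\bP$ of every vertex of the block. In particular the block has at most $n=O(\Lambda^3)$ vertices.

Next, $(P_1/r,P_2)$ is irregular exactly when some nonzero $\bW\in\Z^2$ satisfies
$$r\mid W_1,\qquad|W_2|\le VQ^{-3/4},\qquad|\det(\bP,\bW)|\le rQ^{1/4}.$$
For such a vector, \eqref{cramer} gives
$$P_2\det(\bP^*,\bW)=W_2\det(\bP^*,\bP)+\rho_1'\det(\bP,\bW).$$
So its coordinates are $O(\Lambda)$ as well.

The change of coordinates preserves determinants and proportionality modulo $q$, and $W_1=\brho\cdot\bz$. It follows that $\bM$, indexed by triples $(s,q,\bz)$, is determined by the following data: $S$; the class of $\brho$ modulo $\Pi$; and the subsets of a fixed square of side $O(\Lambda)$ in $\Z^2$ cut out by eight half-planes. The half-planes express the bounds for $P_2$, for the slopes and for $W_2$. Half-planes cut only $O(m^2)$ subsets out of a set of $m$ points. Therefore at most $\Lambda^{O(1)}$ distinct matrices $\bM$ occur, with an absolute exponent.

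\emph{Each matrix is good for nearly all $\brho$.} Fix one of these matrices. For an arbitrary $\brho\in\Z^2$, let $\bM(\brho)$ be the submatrix on the vertices $(s,q,\bz)$ such that
$$\brho\not\equiv\mathbf 0\pmod q,\qquad\brho\cdot\bz\equiv0\pmod q.$$
If $\brho$ is the vector of a block with matrix $\bM$, then all the arithmetic vertices of that block are retained. Let
$$k=\Bigl\lceil\frac{C_3\log\Lambda}{\gamma\log D}\Bigr\rceil,\qquad\mathcal W(\brho)=\operatorname{tr}\bigl(\bM(\brho)\bM(\brho)^*\bigr)^k\ge\|\bM(\brho)\|^{2k},$$
where $C_3$ is a large absolute constant. Since $Q=D^{C_1}$, we have $Q^k=x^{o(1)}$.

Suppose first that the residues of $\brho$ modulo the primes of $\QQ$ are uniform and independent. Then at most one class is kept in each family, and each class is kept with probability $(q-1)/q^2\le1/Q$. By Lemma \ref{lgeom}, each row and each column of $\bM$ has at most $Q^3$ nonzero entries, so $\|\bM(\brho)\|\le2Q^3$ always. Lemmas \ref{lsample} and \ref{lblock}, with $z=\LL^2$, give a number $\nu_1\asymp\LL^2\nu$, with $\nu_1\ge 1$, such that
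$$\mathbb E\,\mathcal W\le n\nu_1^{2k}+3n^32^{-\LL^2}(2Q^3)^{2k}\le n\nu_1^{2k}+1.$$

Now $\mathcal W(\brho)$ is a sum over at most $nQ^{6k}$ closed walks. Each term is a constant of modulus at most $4^k$, multiplied by the indicator of a condition on $\brho$ modulo at most $2k$ primes of $\QQ$. So the mean of $\mathcal W$ over the integer points of $[0,4\Lambda U]^2$ differs from $\mathbb E\,\mathcal W$ by
$$\ll nQ^{6k}4^k(2Q)^{2k}/U\ll1.$$
By Markov's inequality, the proportion of these points with $\|\bM(\brho)\|>D^{\gamma/10}\nu_1$ is
$$\ll nD^{-\gamma k/5}\le n\Lambda^{-C_3/5}.$$

Call a block bad if this inequality holds for its own $\bM$ and $\brho$. We sum over the $\Lambda^{O(1)}$ matrices, and use \eqref{mult} and $U^2\le Dx$. The number of bad blocks is $\ll x\Lambda^{O(1)-C_3/5}$. Each contributes $O(n^2)$ to the sum over arithmetic vertices, so for $C_3$ large their total contribution is $O(x)$.

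Any other block contributes at most $D^{\gamma/10}\nu_1$ times its number of arithmetic vertices. Hence
$$\Sigma^{\rm reg}\ll2^{2K-J}\bigl(D^{\gamma/10}\nu_1\,2^JQx+x\bigr).$$
This proves Proposition \ref{pdet}, and with it Proposition \ref{pminor}.

\subsection{The major arcs}
Let $c=\one_\QQ*f$, which is supported on $m\le10QX$, and put
$$\mathcal M=\sum_{m,m'}c(m)\overline{c(m')}\phi_1(m-m')=\sum_{\theta\in\Theta}\int\Bigl|\frac1Z\sum_{\xi<m\le\xi+Z}c(m)\ee(\theta m)\Bigr|^2d\xi.$$
By \eqref{fnorm}--\eqref{phihat}, $\mathcal M\ll\|c\|^2\ll\LL^4\fN$.

Expand $\|R\|^2=\sum_{q,q'}\sum_hf(q'h)\overline{f(qh)}$. The terms $q=q'$ contribute $O(\LL\|f\|^2)$. For $q\ne q'$, the equation $qj=q'j'$ means that $j=q'h$ and $j'=qh$. The terms $q=q'$ in $\mathcal M$ are nonnegative. Since $\phi_0=\phi+\phi_1$, Proposition \ref{pminor} gives
\begin{equation}\label{RM}
\|R\|^2\le\mathcal M+O(D^{-\gamma/3}\fN).
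\end{equation}

\emph{Passage to Dirichlet polynomials.} Let $T=XB^6$ and
$$c_\theta(\xi)=\sum_mc(m)\ee(\theta m)\,\frac{T}{\sqrt{m\xi}}\,\one_{0\le\log(\xi/m)\le1/T}.$$
Here each $m$ is replaced by a bump of mass $1+O(1/T)$ and of width $O(Z/B^3)$. By Cauchy's inequality, the functions
$$\frac1Z\sum_{\xi<m\le\xi+Z}c(m)\ee(\theta m)\qquad\text{and}\qquad\frac1Z\int_\xi^{\xi+Z}c_\theta$$
therefore differ by $O(B^{-3}\|c\|)$ in $L^2$. The second has norm at most $\|c_\theta\|_2$. As $|\Theta|\le B^2$, Plancherel's formula yields
\begin{equation}\label{Mplanch}
\mathcal M\le\frac1{2\pi}\sum_{\theta\in\Theta}\int|\widehat c(\theta,t)|^2\min\Bigl(1,\frac{4T^2}{t^2}\Bigr)dt+O(\fN/D).
\end{equation}
For $\theta$ with denominator $b$, we have
$$\widehat c(\theta,t)=\sum_{a\bmod b}P_{a,b}(t)\widehat f(a\theta,t),\qquad P_{a,b}(t)=\sum_{\substack{q\in\QQ\\q\equiv a\ (b)}}q^{-1/2-it}.$$

Let $T_1=XB^{17}$. Let $\TT$ be the set of $|t|\le T_1$ such that $|P_{a,b}(t)|\ge Q^{1/2-\sigma}$ for some $a$ and some $b\le B$. Apply the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} to $P_{a,b}^k$, now with $k=\lceil\log T_1/\log Q\rceil$. It bounds the measure of $\TT$ by
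$$\ll B^22^kk!\,Q^{2\sigma k}\le B^2Q^{3\sigma k}.$$
This is less than $x^{7\sigma}$, so Lemma \ref{lbessel} applies to $\TT$.

The same theorem gives $\int_{|t|\le T'}|\widehat f(\theta,t)|^2dt\ll(T'/X)\|f\|^2$ for $T'\ge X$. The part $t\notin\TT$ of \eqref{Mplanch} is thus
$$\ll B^4\bigl(Q^{1-2\sigma}B^6+QB^{-5}\bigr)\|f\|^2\ll\fN/D,$$
the two terms coming from $|t|\le T_1$ and $|t|>T_1$.

For a reduced fraction $a/b\in\Theta$, with $\bar q$ the inverse of $q$ modulo $b$, put
$$c^*(a/b,t)=\sum_{q\in\QQ}q^{-1/2+it}\widehat f(a\bar q/b,t).$$
The sums of $|c^*(a/b,t)|^2$ and of $|\widehat c(a/b,t)|^2$ over the reduced classes $a$ are equal. To see this, expand the first square, exchange $q$ and $q'$, and replace $a$ by $aqq'$. Hence \eqref{RM} and \eqref{Mplanch} give
\begin{equation}\label{Rc}
\|R\|^2\le\frac1{2\pi}\sum_{\theta\in\Theta}\int_\TT|c^*(\theta,t)|^2dt+O(D^{-\gamma/3}\fN).
\end{equation}

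\emph{Comparison of $c^*$ with $\widehat R$.} We claim that
\begin{equation}\label{L1}
\sum_{\theta\in\Theta}\int_\TT|\widehat R-c^*|\,dt\ll D^{O(1)}\sqrt{x/Q},\qquad\sum_{\theta\in\Theta}\int_\TT|c^*|\,dt\ll D^{O(1)}\sqrt{Qx}.
\end{equation}
From the definitions,
$$(\widehat R-c^*)(a/b,t)=\sum_{q\in\QQ}q^{1/2+it}\sum_jf(j)\,\ee(a\bar qj/b)\,j^{-1/2-it}\Bigl(\one_{q\mid j}-\frac1q\Bigr).$$
Write $j=(uv+1)/d$, fix $d$, and split $u$ and $v$ into classes modulo $bd$. This costs a factor $D^{O(1)}$. The condition $d\mid uv+1$ and the factor $\ee(a\bar qj/b)$ then no longer vary with $u$ and $v$. Also, $q\mid j$ means $q\mid uv+1$.

To separate $u$ from $v$, apply Mellin inversion to a smoothly truncated form of $(1+1/\xi)^{-1/2-it}$. For $x\le uv\le4x$ and $|t|\le T_1$ we obtain
$$(uv+1)^{-1/2-it}=\int\mu_t(\tau)(uv)^{-1/2-it-i\tau}d\tau,\qquad\mu_t(\tau)\ll\frac{(1+T_1/x)^2}{1+\tau^2}\ll\frac{D^{O(1)}}{1+\tau^2}.$$
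Fix $\tau$, and absorb $u^{-i\tau}$, $v^{-i\tau}$ and the residue classes into new sequences $\alpha',\beta'$, still bounded by $1$. By Lemma \ref{ltypeI}, Cauchy's inequality in $t$, and Lemma \ref{lbessel} with $\Theta'=\Theta_\QQ$,
$$\int_\TT\sum_{q\in\QQ}\Bigl|\sum_{u,v}\frac{\alpha'_u\beta'_v}{(uv)^{1/2+it}}\Bigl(\one_{q\mid uv+1}-\frac1q\Bigr)\Bigr|dt\ll\frac{\|\alpha'\|\|\beta'\|}Q\ll\frac{\sqrt x}Q.$$
This proves the first bound in \eqref{L1}. The same separation, followed by Lemma \ref{lbessel} with $\Theta'=\{0\}$, gives $\int_\TT|\widehat f(\theta,t)|dt\ll D^{O(1)}\sqrt x$ for each $\theta\in\Theta$. The second bound follows.

\subsection{End of the proof}
Trivially $c^*\ll Q^{1/2}\|f\|\ll D^{O(1)}\sqrt{Qx}$. By \eqref{L1}, we may replace $c^*$ by $\widehat R$ in \eqref{Rc}, with an error $D^{O(1)}x\ll\fN/D$.

For sequences supported in $\HH$, consider the Hermitian form
$$[G,G']=(1+x^{-\sigma/2})\sum_hG(h)\overline{G'(h)}-\frac1{2\pi}\sum_{\theta\in\Theta}\int_\TT\widehat G(\theta,t)\overline{\widehat{G'}(\theta,t)}\,dt.$$
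It is positive semidefinite by Lemma \ref{lbessel}. We have just shown that $[R,R]\ll D^{-\gamma/3}\fN$, and clearly $[F,F]\le2\|F\|^2$. Cauchy's inequality for this form, together with \eqref{unif} and \eqref{L1}, gives
$$\sum_h\overline{F(h)}R(h)\ll D^{-\gamma/6}\fN^{1/2}\|F\|+\eta\sqrt H\,D^{O(1)}\sqrt{Qx}.$$
Since $\sqrt{Qx}\le\fN^{1/2}=\fD Q\sqrt H$, Theorem \ref{th3} is proved. \qed

\section{Proof of Theorem \ref{th1}}

\subsection{A criterion for divisibility}
For a set $\CS\subset[1,H]$ of integers, define a sequence supported in $\HH$ by
$$F_\CS(h)=\sum_{\ell\in\CS}\Bigl(\one_{\ell\mid h}-\frac1\ell\Bigr)\qquad(h\in\HH).$$

\begin{proposition}\label{pcrit}
Let $0<\gamma\le1/10$, $C_0=200/\gamma$ and $N\ge N_0(\gamma)$. Suppose that $|\A|,|\B|\ge\delta N$, where
$$\exp\bigl(-(\log N)^{1/2-2\gamma}\bigr)\le\delta\le1/\log N.$$
Then the parameters of Theorem \ref{th3} can be chosen with
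$$\delta^2N^2/16\le x\le N^2,\qquad\delta^{-C_0}\le D\le\delta^{-3C_0},$$
in such a way that the following holds. If $\CS\subset[1,H]$ satisfies $\sum_{\ell\in\CS}1/\ell\ge\delta$, and if $F_\CS$ satisfies \eqref{unif} with $\eta=D^{-C_2-1}$, then some $\ell\in\CS$ divides some $ab+1$ with $a\in\A$, $b\in\B$.
\end{proposition}

\begin{proof}
Discard the elements up to $\delta N/2$ and dissect dyadically. We find $U,V\in(\delta N/4,N/2]$ such that $\A'=\A\cap(U,2U]$ and $\B'=\B\cap(V,2V]$ have at least $\delta U/2$ and $\delta V/2$ elements. By symmetry we may take $V\le U$. Put $x=UV$, $\alpha=\one_{\A'}$ and $\beta=\one_{\B'}$.

Let $y$ be the least integer with $y^K\ge\delta^{-C_0}$. Then \eqref{ycond} holds, and $(2y)^K\le\delta^{-3C_0}$. Any $D$ between $y^K$ and $(2y)^K$ satisfies $U\le DV$.

We choose $\DD$ by an entropy argument. Let $a$ be uniformly distributed on $\A'$, and let $\mathsf H$ denote Shannon entropy. Each class modulo $\Pi$ has probability at most $4/(\delta\Pi)$, so
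$$\log\Pi-\mathsf H(a\bmod\Pi)\le\log(4/\delta).$$
Let $d$ run over the $\fD$ divisors of $\Pi$ with $K$ prime factors. By Han's inequality \cite[Theorem 17.6.1]{CT}, the mean of $\mathsf H(a\bmod d)$ is at least $(K/J)\mathsf H(a\bmod\Pi)$. The mean of $\log d$ is $(K/J)\log\Pi$. So the mean of the nonnegative quantity $\log d-\mathsf H(a\bmod d)$ is at most
$$(K/J)\log(4/\delta)\ll K^2(\log y)^2/y=o(1).$$
The same is true for $\B'$. By Pinsker's inequality \cite[Lemma 11.6.1]{CT}, for at least half of these $d$ both sets are distributed modulo $d$ within total variation $1/100$ of the uniform law.

For such a $d$, each set gives probability at least $1/(2d)$ to all but $d/50$ classes. Moreover $\varphi(d)\ge d(1-K/y)\ge9d/10$. Pairing each invertible class with the negative of its inverse, we get
$$\#\{(a,b)\in\A'\times\B':d\mid ab+1\}\ge\frac{|\A'||\B'|}{8d}\ge\frac{\delta^2x}{32d}.$$
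Some range $d\sim D$, with $D=2^iy^K$ and $0\le i<K$, contains at least $\fD/(2K)$ of these $d$. Let $\DD$ be the set of them.

Split $a$ and $b$ into classes modulo $d$, and apply Lemma \ref{ltypeI} and the large sieve \cite[Theorem 7.11]{IK}. This gives
$$\sum_{q\in\QQ}\#\{(a,b):dq\mid ab+1\}=\#\{(a,b):d\mid ab+1\}\sum_{q\in\QQ}\frac1q+O(Dx/Q),$$
the pairs being taken in $\A'\times\B'$. Summing over $d\in\DD$,
$$\sum_hR(h)\gg\frac{\delta^2\fD x}{DK\log Q}\gg\delta^3\fD QH.$$

Suppose that no $\ell\in\CS$ divides any $ab+1$. Then $R$ vanishes on the multiples of each $\ell\in\CS$, whence
$$\Bigl|\sum_hF_\CS(h)R(h)\Bigr|=\sum_{\ell\in\CS}\frac1\ell\ \sum_hR(h)\gg\delta^4\fD QH.$$
On the other hand $|F_\CS(h)|\le\tau(h)+O(\LL)$, so $\|F_\CS\|\ll\LL^2\sqrt H$. Theorem \ref{th3} bounds the same sum by
$$\ll\fD QH\bigl(D^{-\gamma/6}\LL^2+D^{-1}\bigr)\ll\delta^{30}\fD QH.$$
This is a contradiction for large $N$.
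\end{proof}

\subsection{Completion of the proof}
Apply Proposition \ref{pcrit} with $\gamma=\eps/2$ and with the set $\CS$ of Theorem \ref{th1}. Here $\log D$ and $\log Q$ are $O_\eps((\log N)^{1/2-\eps})$. Each $\ell\in\CS$ is therefore coprime to every $b\le B$, and it satisfies
$$H/(4\ell)\ge\exp\bigl(\tfrac12(\log N)^{5/6}\bigr).$$
Let $\theta\in\Theta$ and $|t|\le x^2$. The rationals $\theta\ell$ and $\theta$ have the same denominator. Write $h=\ell m$ and sum over $m$ by Lemma \ref{lexp} and partial summation. We find
\begin{equation}\label{multiples}
\sum_{\substack{h\in\HH\\\ell\mid h}}\frac{\ee(\theta h)}{h^{1/2+it}}=\frac{\one_{\theta\in\Z}}\ell\int_\HH\frac{d\xi}{\xi^{1/2+it}}+O\Bigl(\frac{\sqrt H}\ell\exp\bigl(-c\sqrt{\log N}\bigr)\Bigr),
\end{equation}
with an absolute $c>0$. The formula also holds for $\ell=1$. The main terms cancel in $\widehat{F_\CS}$, so \eqref{unif} holds with $\eta\ll\LL\exp(-c\sqrt{\log N})$. This is smaller than $D^{-C_2-1}$ for large $N$. As no element of $\CS$ divides any $ab+1$, Proposition \ref{pcrit} forces $\sum_{\ell\in\CS}1/\ell<\delta$. \qed

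\subsection{Proof of Corollary \ref{cor}}
Put $X_0=N^2\exp(-(\log N)^{5/6})$. The reciprocals of the primes in $(X_0/2,X_0]$ have a sum $\gg1/\log N$, which exceeds $\delta$. So one of these primes divides some $ab+1$.

Next, let $k=\lceil2(\log N)^{1/6}\rceil$, and consider the primes in $((X_0/2)^{1/k},X_0^{1/k}]$. They lie between $\exp(\sqrt{\log N})$ and $\exp((\log N)^{5/6})$. By the prime number theorem, their reciprocals have a sum at least $1/(4\log N)$. The products $\ell$ of $k$ such primes lie in $(X_0/2,X_0]$, and
$$\sum\frac1\ell\ge\frac{(4\log N)^{-k}}{k!}\ge\exp\bigl(-(\log N)^{1/5}\bigr)>\delta.$$
So one of them divides some $ab+1$. The quotient is at most $3\exp((\log N)^{5/6})$. \qed

\section{Proof of Theorem \ref{th2}}

Apply Proposition \ref{pcrit} with $\gamma=1/20$ and with $\delta_1=\delta/(\log N)^2$ in place of $\delta$. Thus $D\le\delta_1^{-O(1)}$ with an absolute exponent, and $\log D\ll(\log N)^{1/3-\eps}$. Let $M=D^{2C_2+14}$, and let $\CS$ be the set of primes $\ell\sim H/M$. For large $N$ we have $\delta_1\le\sum_{\ell\in\CS}1/\ell\le1$. We check \eqref{unif} for $F_\CS$.

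If $|t|\le M^{1/2}$, the first bound of Lemma \ref{lexp} gives \eqref{multiples} with the error term $O(BM^{1/2}H^{-1/2})$, for $\ell\in\CS$ and for $\ell=1$. Summing over $\CS$, we get
$$\widehat{F_\CS}(\theta,t)\ll BM^{-1/2}\sqrt H.$$

If $M^{1/2}<|t|\le x^2$, the constant term of $F_\CS$ contributes $O(M^{-1/2}\sqrt H)$, by Lemma \ref{lexp}. The other term is
$$\sum_{m\le5M}m^{-1/2-it}\sum_{\substack{\ell\in\CS\\m\ell\in\HH}}\ee(\theta m\ell)\,\ell^{-1/2-it}.$$
For each $m$, expand $\ee(\theta m\ell)$ into at most $B$ Dirichlet characters of $\ell$, with coefficients bounded by $1$. Lemma \ref{lprime} and partial summation then give
$$\widehat{F_\CS}(\theta,t)\ll B\LL^2\bigl(M^{-1/2}+\exp(-\LL^{1/3-\eps/2})\bigr)\sqrt H.$$

In both cases the bound is less than $D^{-C_2-1}\sqrt H$ for $N\ge N_0(\eps)$. Hence some $ab+1$ is divisible by a prime
$$\ell>\frac HM=\frac x{DQM}\ge\delta_1^{O(1)}N^2\ge\Bigl(\frac\delta{\log N}\Bigr)^CN^2,$$
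with $C$ absolute. \qed

\end{document}
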